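\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\pa}{\partial}
\newcommand{\bo}{\partial M}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\ep}{\epsilon}
\newcommand{\fol}{\mathsf{x}}
\newcommand{\lev}{\mathsf{c}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sJ}{\mathsf J}
\newcommand{\Hess}{\operatorname{Hess}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Boundary rigidity and the transform of the curvature]{Local and global boundary rigidity and the X-ray transform of the curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C24, 53C65, 35R30}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of the rigidity theorems of Stefanov, Uhlmann and Vasy in dimension $n\ge3$. These say that the boundary distance function determines a Riemannian metric near a strictly convex boundary point, and that the lens data determine it in any region with a strictly convex foliation, in both cases up to isometry.

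We take as the unknown the difference of the two curvature tensors, written in parallel frames. A comparison of Jacobi fields shows that a weighted X-ray transform of this difference vanishes, up to a small error. This transform is elliptic and has no gauge, and the estimate it requires follows from Plancherel's theorem.
\end{abstract}

\maketitle

\section{Introduction and the main result}

The \emph{boundary rigidity} problem asks one to recover a Riemannian metric $g$ on a manifold $M$ from the distances $d_g$ between points of $\bo$. Physically, one wants to find an anisotropic wave speed from travel times. A diffeomorphism that fixes $\bo$ pointwise does not affect these distances, so $g$ can at best be found up to such a map.

Michel \cite{Michel} conjectured that this is the only ambiguity for simple manifolds. The radial case goes back to Herglotz \cite{Herglotz}, and the conformal case to Muhometov \cite{Mu}. Pestov and Uhlmann \cite{PU} proved the conjecture for surfaces. In higher dimensions there are results near flat metrics \cite{SU-MRL,BI} and near generic simple ones \cite{SU-JAMS}. Stefanov, Uhlmann and Vasy \cite{SUV} solved the problem in dimension $n\ge3$ with a convexity assumption in place of simplicity. Our purpose is to give a much simpler proof of their Theorems 1.1--1.4, which we state below with the same numbering.

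Throughout, $M$ is a smooth manifold with boundary of dimension $n\ge3$, and $g,\hat g$ are smooth metrics on it. Strict convexity of $\bo$ means that its second fundamental form is positive definite. An \emph{isometric embedding} of an open set $O\subset M$ is a diffeomorphism $\psi:O\to\psi(O)\subset M$ with $g=\psi^*\hat g$. We say that it \emph{fixes the boundary} if it is the identity on $O\cap\bo$.

\begin{thm}\label{thm:local}
{\rm(i)} Let $\bo$ be strictly convex at $p$ for $g$ and $\hat g$, and let $d_g=d_{\hat g}$ on $U\times U$, where $U$ is a neighborhood of $p$ in $\bo$. Then some neighborhood of $p$ in $M$ has an isometric embedding fixing the boundary.

{\rm(ii)} If these assumptions hold at every $p\in\bo$, then some neighborhood of $\bo$ has an isometric embedding fixing the boundary.
\end{thm}

The neighborhood can be described by a function $\fol$ satisfying the \emph{foliation condition}
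\begin{equation}\label{F}
d\fol\ne0,\qquad \Hess_g\fol>0\ \text{ on }\ker d\fol .
\end{equation}
In the language of \cite{SUV}, the level sets of $\fol$ are strictly concave from the superlevel sets.

\begin{thm}\label{thm:precise}
Let $\fol\le0$ be smooth on $M$, with $\{\fol\ge-\delta\}$ compact for some $\delta>0$. Assume that $\{\fol=0\}\subset\bo$, and that at the points of this set \eqref{F} holds and $\bo$ is strictly convex for both metrics. Then there is $c_0>0$ with the following property. If $0<c<c_0$, $O_c=\{\fol>-c\}$, and $d_g=d_{\hat g}$ for pairs of points of $O_c\cap\bo$, then $O_c$ has an isometric embedding fixing the boundary.
\end{thm}

In \cite{SUV}, the function in this theorem is the signed distance from a hypersurface in an extension of $M$.

The global results use the \emph{lens data}. A \emph{chord} is a unit speed geodesic segment that has its ends on $\bo$ and otherwise lies in the interior $M^\circ$. Each $\beta$ in the closed unit ball bundle $B\bo$ with $|\beta|<1$ is the tangential part of a unique inward unit vector. If this vector starts a chord, let $\ell(\beta)$ be its length and $\cL(\beta)\in B\bo$ the tangential part of its final velocity. Otherwise put $\ell(\beta)=\infty$. At a strictly convex point, a unit vector $\beta$ is assigned the degenerate chord, with $\ell(\beta)=0$ and $\cL(\beta)=\beta$. The lens data of $g$ and $\hat g$ \emph{agree} on $D\subset B\bo$ if the metrics induced on $\bo$ agree at the base points of $D$ and $(\cL,\ell)=(\hat\cL,\hat\ell)$ on $D$.

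\begin{thm}\label{thm:global}
Let $M$ be compact, with $\bo$ strictly convex for $g$ and $\hat g$. Assume that some $\fol\in C^\infty(M)$ satisfies \eqref{F} everywhere. If $g$ and $\hat g$ have the same lens data, then $g=\psi^*\hat g$ for a diffeomorphism $\psi:M\to M$ fixing the boundary.
\end{thm}

We deduce all three theorems from the semiglobal one.

\begin{thm}\label{thm:semi}
Let $\fol\in C^\infty(M)$, and let $M_0=\{\fol\ge\lev_0\}$ be compact. Assume that \eqref{F} holds on $M_0$ and that $\bo$ is strictly convex for both metrics along $M_0\cap\bo$. Suppose that the lens data agree on a neighborhood $D$ of the set of those $\beta$ whose $g$-chords, degenerate or not, are tangent to a level set of $\fol$ at a point of $M_0$. Then some neighborhood of $M_0$ has an isometric embedding fixing the boundary.
\end{thm}

Rigidity under sign conditions on the curvature, or in the absence of focal points, follows from these theorems as in \cite[Section~8]{SUV}. The foliation condition does not follow from simplicity; see Lam \cite{Lam} and the references there.

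\section{The approach}

We describe the earlier methods first, and then the change we make. The proofs in later sections use only textbook facts from Riemannian geometry and Fourier analysis.

\subsection{The X-ray transform on functions}
Uhlmann and Vasy \cite{UV} inverted the local X-ray transform by averaging over geodesics nearly tangent to a convex foliation $x=\mathrm{const}$ and conjugating by an exponential weight. Matrix weights were treated in \cite{PSUZ}. Vasy \cite{Vasy} later used the weight $e^{x/\ep^2}$, geodesics at angle $O(\ep)$ to the leaves, and the derivatives $\ep^2\pa_x$, $\ep\pa_y$. Our operator $N_\ep$ is his operator with a matrix weight. We need it only near one point, so we can freeze its coefficients and avoid a pseudodifferential calculus.

\subsection{The metric as the unknown}
The pseudolinearization identity of Stefanov and Uhlmann \cite{SU-MRL} turns equality of lens data into the vanishing of a weighted transform of $g^{-1}-\hat g^{-1}$ and its first derivatives. In a fixed conformal class this transform is elliptic in the derivatives, and the remaining term is absorbed by a Poincar\'e inequality \cite{SUV-conf}.

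For general metrics in normal coordinates it is not elliptic, and this is the main difficulty in \cite{SUV}. It is overcome there by computing a symbol to subprincipal order, proving radial point estimates in the scattering calculus, sharpening the solenoidal gauge inversion of \cite{SUV-tensor}, and perturbing in Sobolev spaces adapted to the degeneracy. We neither use nor reprove those linear results.

\subsection{The curvature as the unknown}
Equal lens data imply that Jacobi fields propagate in the same way. We write both metrics in normal coordinates, with frames parallel along the normal lines. Let $r$ be the difference of the curvature tensors. Let $q$ collect the differences of the frames and of the connection coefficients. A Wronskian computation gives
\[
\int \big[r(J,\dot\gamma,\dot\gamma,\hat J)+O(t)\,q\big]\,dt=0
\]
along geodesics $\gamma(t)$, where $J$ and $\hat J$ are Jacobi fields of the two metrics.

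The first term is elliptic in $r$ for a simple reason. Every $2$-plane meets every hyperplane, and sectional curvatures determine a curvature tensor. Hence, for an algebraic curvature tensor $u$,
\begin{equation}\label{alg}
u(\cdot,v,v,\cdot)=0\ \text{ for all $v$ in a hyperplane}\quad\Longrightarrow\quad u=0 .
\end{equation}
The second term is of lower order, because the structure equations recover $q$ from $r$ by an ODE in $x$, with no tangential derivatives. In norms weighted by $e^{x/\ep^2}$, inverting the transform costs $\ep^{-2}$, the ODE gains $\ep^2$, and the factor $t$ gains another $\ep$. So $q$ can be absorbed, as in the conformal case.

Several ingredients have precedents. That curvature in a parallel frame determines a metric is Cartan's theorem \cite[Chapter~1]{CE}. In Euclidean space the X-ray transform of a $2$-tensor determines its Saint-Venant tensor, which is the linearized curvature \cite[Chapter~2]{Sh}. Pseudolinearizations containing a field strength appear for magnetic and Yang--Mills fields in \cite{Zhou,PUZ}. Alexakis and Lassas \cite{AL} use Jacobi fields for lens rigidity of surfaces, by a method that does not involve ray transforms. We have not found the identity above, or its use through \eqref{alg}, in the literature.

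Section~\ref{sec:transform} proves the estimate for the transform. Section~\ref{sec:local} uses it to continue an isometry across a convex hypersurface. Section~\ref{sec:rigidity} deduces the theorems.

\section{The transform on curvature tensors}\label{sec:transform}

\subsection{The estimate}
Write $z=(y,x)\in\R^{n-1}\times\R$. Let $Q$ be an open cube centered at $0$, and let $\|\cdot\|$ be the norm of $L^2(Q)$. Let $g=dx^2+h(x,y,dy)$ be a metric near $\overline Q$ for which $x$ satisfies \eqref{F} at $0$. Fix an orthonormal frame $e_1,\dots,e_n$, with $e_n=\pa_x$, that equals the coordinate frame at $0$. We identify vectors with their components in this frame, and call them \emph{horizontal} if they are orthogonal to $e_n$. Let $\gamma_{z,v}$ be the geodesic from $z$ with initial velocity $v$.

For $\omega\in\sphere^{n-2}$ and $\lambda\in\R$,
\[
\gamma_{z,(\omega,\lambda)}(t)=z+t\,(G,\lambda+\alpha t),
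\]
where $G\in\R^{n-1}$ and $\alpha\in\R$ are smooth in $(z,t,\omega,\lambda)$. At $z=0$, $t=0$ we have $G=\omega$. If also $\lambda=0$, then $\alpha=\alpha_0(\omega)>0$ by \eqref{F}. Put
\begin{equation}\label{change}
t'=|G|t,\qquad \omega'=G/|G|,\qquad \lambda'=(\lambda+\alpha t)/|G|,
\end{equation}
so that $\gamma_{z,(\omega,\lambda)}(t)=z+t'(\omega',\lambda')$. At $z=0$, $t=0$ the map $(t,\omega,\lambda)\mapsto(t',\omega',\lambda')$ fixes every point and has Jacobian $1$. Let $T>0$ be so small that, for $|z|,|t|,|\lambda|\le T$, this map is a diffeomorphism onto its image, $\alpha$ and $|G|$ are positive, and the geodesics stay in $Q$. Fix $\kappa\in C_c^\infty(-T,T)$ equal to $1$ on $[-T/2,T/2]$.

Let $\cR$ be the space of complex-valued $4$-linear forms on $\R^n$ with the symmetries of a Riemann curvature tensor. Let $\cV\subset\R^n\times\R^n$ be a neighborhood of the set of $(0,v)$ with $v$ horizontal and of unit length.

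\begin{prop}\label{prop:est}
Let $\sJ,\hat\sJ$ be $n\times n$ matrices and $\mathsf D$ a trilinear form on $\R^n\times\R^n\times\R^m$, all depending smoothly on $(z,v,t)\in\cV\times[-T,T]$, with $\sJ=\hat\sJ=I$ at $t=0$. Let $r:\overline Q\to\cR$ and $q:\overline Q\to\R^m$ be smooth, and let the support of $r$ meet $\{x\ge0\}$ at most at $0$. Suppose that
\begin{equation}\label{identity}
\int\kappa(t)\Big[r(\sJ a,\sJ v,\sJ v,\hat\sJ b)+t\,\mathsf D(a,b,q)\Big]dt=0
\end{equation}
for all $(z,v)\in\cV$ and $a,b\in\R^n$, where $r$ and $q$ are evaluated at $\gamma_{z,v}(t)$. Then there are $c,C>0$ such that, for small $\ep>0$,
\begin{equation}\label{est}
\ep^2\|e^{x/\ep^2}r\|\le C\ep\|e^{x/\ep^2}q\|+Ce^{-c/\ep^2}.
\end{equation}
\end{prop}

\subsection{The operator $N_\ep$ and its symbol}
We rescale by
\[
t=\ep s,\qquad\lambda=\ep\mu,\qquad\Lambda=\operatorname{diag}(1,\dots,1,\ep),\qquad D_\ep=-i(\ep\pa_y,\ep^2\pa_x).
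\]
For the rest of this section $v=(\omega,\mu)$ ranges over the cylinder $\cC=\sphere^{n-2}\times\R$, and the initial velocity is $\Lambda v=(\omega,\lambda)$. The variable $z$ ranges over a small closed ball $B$ centered at $0$, and $\ep$ is small. We write $B_\delta=\{|z|<\delta\}$ and $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$.

An \emph{amplitude} is a matrix $w$ whose entries have the form $\kappa(t)\chi(v)f$. Here $\chi\in C_c^\infty(\cC)$, and $f$ is a polynomial in $(s,\mu,\ep)$ with coefficients smooth in $(z,t,\omega,\lambda)$. We write $w_0(s,v)$ for its value at $z=0$, $\ep=0$. For $u\in C^\infty(\overline Q)$ define
\begin{equation}\label{N}
N_\ep u(z)=e^{x/\ep^2}\int_\cC\int_\R w\,\big(e^{-x/\ep^2}u\big)\big(\gamma_{z,\Lambda v}(\ep s)\big)\,ds\,dv .
\end{equation}
Only the values of $u$ on a fixed compact subset of $Q$ enter. So in proving upper bounds we may take $u\in C_c^\infty(Q)$.

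\begin{lemma}\label{lem:symbol}
We have $N_\ep=\sigma(z,\ep,D_\ep)$, where $\sigma(z,\ep,\zeta)$ is smooth up to $\ep=0$, and $\sigma$ and each of its derivatives are $O(\langle\zeta\rangle^{-1})$. With $\zeta=(\eta,\xi)$, the symbol $\sigma_0=\sigma(0,0,\cdot)$ is
\begin{equation}\label{finite}
\sigma_0(\zeta)=\int_\cC\int_\R e^{is\eta\cdot\omega-(1-i\xi)(\mu s+\alpha_0(\omega)s^2)}\,w_0(s,v)\,ds\,dv .
\end{equation}
The function $\langle\zeta\rangle\sigma_0(\zeta)$ extends continuously to the radial compactification $\overline{\R^n}$. Its value at infinity in the direction $\hat\zeta$ is
\begin{equation}\label{infinite}
2\pi\int_{\sphere^{n-1}\cap\hat\zeta^\perp}|v|^{n-1}w_0(0,v)\,d\theta,\qquad\text{where }\theta=v/|v|,\ v\in\cC .
\end{equation}
\end{lemma}

\begin{proof}
Change variables by \eqref{change}, with $t'=\ep s'$ and $\lambda'=\ep\mu'$. Thus $s'=|G|s$ and $\mu'=(\mu+\alpha s)/|G|$. The Jacobian is that of \eqref{change}, so it is a smooth function of $(z,\ep s',\omega',\ep\mu')$. The exponentials in \eqref{N} combine to
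\[
e^{-s'\mu'}=e^{-\mu s-\alpha s^2}.
\]
On the support of $w$, $\mu$ is bounded and $\alpha$ is bounded below. Hence $|s'|+|\mu'|\le C\langle s\rangle$, and this factor decays rapidly in $(s',\mu')$. Differentiation produces only polynomial factors. Dropping the primes, we obtain
\[
N_\ep u(z)=\int_\cC\int_\R A(z,\ep,s,v)\,u(z+\ep s\Lambda v)\,ds\,dv ,
\]
where $A$ is smooth up to $\ep=0$ and, with all its derivatives, decays rapidly in $(s,\mu)$ uniformly in the other variables. Therefore $N_\ep$ has the symbol
\[
\sigma=\int_\cC\int_\R e^{is\zeta\cdot v}A\,ds\,dv .
\]
Undoing the change of variables at $z=0$, $\ep=0$ gives \eqref{finite}.

With $\theta=v/|v|$ we have $dv=|v|^n d\theta$. Suppressing $z$ and $\ep$, we get
\[
\sigma=\int_{\sphere^{n-1}}F(\zeta\cdot\theta,\theta)\,d\theta,\qquad F(\tau,\theta)=|v|^n\int_\R e^{is|v|\tau}A(s,v)\,ds .
\]
Two integrations by parts give $|F|\le C|v|^{-1}\langle\tau\rangle^{-2}$. In particular, $F$ extends continuously by zero to $\theta=\pm e_n$. Slicing the sphere by $\tau=\zeta\cdot\theta$ gives
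\[
|\zeta|\,\sigma=\int_{-|\zeta|}^{|\zeta|}\int_{\sphere^{n-1}\cap\zeta^\perp}F\Big(\tau,\frac{\tau\zeta}{|\zeta|^2}+\varrho\,\theta'\Big)\varrho^{\,n-3}\,d\theta'\,d\tau,\qquad\varrho=\Big(1-\frac{\tau^2}{|\zeta|^2}\Big)^{1/2}.
\]
Since $n\ge3$, this is bounded. A derivative of $\sigma$ in $z$, $\ep$ or $\zeta$ is an integral of the same type, so it obeys the same bound. Finally, dominated convergence and the formula $\int F\,d\tau=2\pi|v|^{n-1}A(0,v)$ give the limit \eqref{infinite}.
\end{proof}

Put $\cD u=(u,D_\ep u)$. We call $N_\ep$ \emph{elliptic} if $\langle\zeta\rangle\sigma_0(\zeta)$ is injective at every point of $\overline{\R^n}$.

\begin{lemma}\label{lem:L2}
Uniformly in small $\ep$,
\begin{equation}\label{upper}
\|\cD N_\ep u\|_{L^2(B)}\le C\|u\| .
\end{equation}
If $N_\ep$ is elliptic, there is $\delta>0$ such that, uniformly in small $\ep$,
\begin{equation}\label{lower}
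\|u\|\le C\|\cD N_\ep u\|_{L^2(B)}+C\|u\|_{L^2(Q\setminus B_\delta)} .
\end{equation}
\end{lemma}

\begin{proof}
We use a classical observation. Let $S(z,\zeta)$ and its $z$-derivatives be bounded on $B\times\R^n$. Sobolev's inequality in a parameter $z'$ gives, for $z\in B$,
\[
|S(z,D_\ep)u(z)|^2\le\sup_{z'\in B}|S(z',D_\ep)u(z)|^2\le C\sum_{|\beta|\le n}\int_B|\pa_{z'}^\beta S(z',D_\ep)u(z)|^2\,dz'.
\]
Integrating in $z$ and using Plancherel's theorem, we see that $S(z,D_\ep)$ is bounded from $L^2(\R^n)$ to $L^2(B)$, uniformly in $\ep$.

The operator $\cD N_\ep$ has the symbol $S=(\sigma,\zeta\otimes\sigma+D_\ep\sigma)$, where $D_\ep$ acts in $z$. By Lemma~\ref{lem:symbol}, $S$ and all its derivatives in $(z,\ep,\zeta)$ are bounded. This proves \eqref{upper}.

In the elliptic case, $S_0=S|_{z=0,\ep=0}=(\sigma_0,\zeta\otimes\sigma_0)$ satisfies $|S_0(\zeta)u|\ge c|u|$, by compactness of $\overline{\R^n}$. Taylor's formula gives $S-S_0=\sum_{j=1}^n z_jS_j+\ep S_{n+1}$, where the $S_j$ have bounded derivatives. Hence
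\[
\|(\cD N_\ep-S_0(D_\ep))u\|_{L^2(B_{3\delta})}\le C(\delta+\ep)\|u\| .
\]
Take $\varphi\in C_c^\infty(B_{3\delta};[0,1])$ equal to $1$ on $B_{2\delta}$. Since $S_0$ is Lipschitz, the commutator
\[
[S_0(D_\ep),\varphi]=(2\pi)^{-n}\int\hat\varphi(k)e^{ik\cdot z}\big(S_0(D_\ep+\ep\Lambda k)-S_0(D_\ep)\big)\,dk
\]
has norm at most $C_\delta\ep$ on $L^2(\R^n)$. So, for $u$ supported in $B_{2\delta}$,
\[
c\|u\|\le\|S_0(D_\ep)\varphi u\|_{L^2(\R^n)}\le\|\cD N_\ep u\|_{L^2(B)}+(C\delta+C'_\delta\ep)\|u\| .
\]
Choose $\delta$, and then $\ep$, so small that the last term is absorbed. For general $u$, split it with a cutoff that is supported in $B_{2\delta}$ and equals $1$ on $B_\delta$, and apply \eqref{upper} to the outer part.
\end{proof}

\subsection{Ellipticity}
Write $\sJ=I+t\sJ_1$, evaluate at $(z,\Lambda v,\ep s)$, and put
\[
P=\Lambda^{-1}\sJ\Lambda=I+s\,(\ep\Lambda^{-1})\,\sJ_1\Lambda .
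\]
Define $\hat P$ from $\hat\sJ$ in the same way. The matrix $\ep\Lambda^{-1}=\operatorname{diag}(\ep,\dots,\ep,1)$ is polynomial in $\ep$. So each triple $(\chi,a,b)$ with $\chi\in C_c^\infty(\cC)$ and $a,b\in\R^n$ defines an amplitude acting on $u\in\cR$ by
\begin{equation}\label{amp}
w\,u=\kappa(t)\chi(v)\,u(Pa,Pv,Pv,\hat Pb).
\end{equation}
At $z=0$, $\ep=0$, the matrices $P$ and $\hat P$ fix $e_n$, change horizontal vectors by multiples of $e_n$, and equal $I$ when $s=0$. We need nothing else about them.

\begin{lemma}\label{lem:elliptic}
There are finitely many triples $(\chi,a,b)$ such that the amplitude with rows \eqref{amp} defines an elliptic operator.
\end{lemma}

\begin{proof}
Fix $\zeta\in\overline{\R^n}$ and $0\ne u\in\cR$. By continuity, and compactness of $\overline{\R^n}\times\{|u|=1\}$, it suffices to find one triple for which $\langle\zeta\rangle\sigma_0(\zeta)u\ne0$. Suppose there is none.

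First let $\zeta$ be at infinity, in the direction $\hat\zeta$. Then $w_0(0,v)u=\chi(v)u(a,v,v,b)$. Since $\chi,a,b$ are arbitrary, \eqref{infinite} gives $u(\cdot,v,v,\cdot)=0$ for $v\in\cC\cap\hat\zeta^\perp$. As $n\ge3$, the multiples of these vectors are dense in $\hat\zeta^\perp$. This contradicts \eqref{alg}.

Now let $\zeta$ be finite. Since $\chi$ is arbitrary, the $s$-integral in \eqref{finite} vanishes on $u$ for each $v$. Taking $\mu=0$, and regarding $\omega$ as a horizontal vector, we find
\begin{equation}\label{gauss}
\int_\R e^{is\eta\cdot\omega-(1-i\xi)\alpha_0(\omega)s^2}\,u(Pa,P\omega,P\omega,\hat Pb)\,ds=0
\end{equation}
for all $\omega,a,b$. Write $u=u_0+u_1+u_2$, where $u_k$ keeps the components with exactly $k$ indices equal to $n$. By antisymmetry, components with more such indices vanish. Each $u_k$ lies in $\cR$, being the coefficient of $\ep^k$ in $\Lambda^*u$.

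Let $u_k$ be the last nonzero term. By \eqref{alg}, there are $\omega\in\sphere^{n-2}$ and $a,b\in\{e_1,\dots,e_n\}$ with $u_k(a,\omega,\omega,b)\ne0$. Exactly $k$ of these four arguments equal $e_n$, and the others are horizontal. Adding multiples of $e_n$ to the horizontal ones produces only components of $u$ with more than $k$ indices $n$, and these vanish. Hence
\[
u(Pa,P\omega,P\omega,\hat Pb)=u_k(a,\omega,\omega,b)\quad\text{for all }s .
\]
The remaining Gaussian integral in \eqref{gauss} is nonzero, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:est}}
Put $r_\ep=\Lambda^*r$, that is, $r_\ep=r(\Lambda\cdot,\Lambda\cdot,\Lambda\cdot,\Lambda\cdot)$. A nonzero component has at most two indices $n$, so
\[
\ep^2|r|\le|r_\ep|\le|r| .
\]
For each triple from Lemma~\ref{lem:elliptic}, apply \eqref{identity} to $\Lambda v,\Lambda a,\Lambda b$. Multiply by $\ep^{-1}e^{x/\ep^2}\chi(v)$ and integrate over $\cC$. The result is
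\[
N_\ep(e^{x/\ep^2}r_\ep)=\ep\,N'_\ep(e^{x/\ep^2}q)\quad\text{on }B .
\]
Here $N_\ep$ is elliptic, and $N'_\ep$ has the amplitude with rows $-\kappa\chi\,s\,\mathsf D(\Lambda a,\Lambda b,\cdot)$. Lemma~\ref{lem:L2} gives
\[
\|e^{x/\ep^2}r_\ep\|\le C\ep\|e^{x/\ep^2}q\|+C\|e^{x/\ep^2}r\|_{L^2(Q\setminus B_\delta)} .
\]
On the compact set $\operatorname{supp}r\setminus B_\delta$ we have $x\le-c$ for some $c>0$. This proves \eqref{est}.\qed

\section{Rigidity across a convex hypersurface}\label{sec:local}

Let $\phi_t$ and $\hat\phi_t$ be the geodesic flows of $g$ and $\hat g$ on the tangent bundle.

\begin{prop}\label{prop:local}
Let $g,\hat g$ be metrics near a point $p$ of a manifold without boundary of dimension $n\ge3$. Let $\rho$ be a smooth function that vanishes at $p$ and satisfies \eqref{F} there, and let $g=\hat g$ on $\{\rho\ge0\}$. Assume that, for each unit vector $v_0\in\ker d\rho(p)$ and all small $T>0$,
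\begin{equation}\label{H}
\hat\phi_{2T}\circ\phi_{-T}=\phi_T\quad\text{in a neighborhood of }v_0 .
\end{equation}
Then $g=\psi^*\hat g$ near $p$, for a local diffeomorphism $\psi$ that is the identity on $\{\rho\ge0\}$.
\end{prop}

There is $T_0>0$ such that the geodesics through all these $v_0$ lie in $\{\rho>0\}$ for $0<|t|\le T_0$. The flows agree in that region. So if \eqref{H} holds for one $T\le T_0$, it holds for all of them, and we may use the same $T$ for every $v_0$.

\subsection{Parallel frames}
In coordinates $z$ centered at $p$, let $H=\{\rho=\nu|z|^2\}$, with $\nu>0$ so small that $H$ is still strictly convex at $p$. Choose coordinates $y$ on $H$, centered and orthonormal at $p$. Let $\Phi(y,x)$ and $\hat\Phi(y,x)$ be the normal exponential maps of $H$ for the two metrics, oriented so that $\rho$ increases with $x$ on a small cube $\overline Q$.

If $\rho(\Phi(y,x))\ge0$, the whole normal segment from $H$ to this point lies in $\{\rho\ge0\}$. Hence $\hat\Phi(y,x)=\Phi(y,x)$, and $\psi=\hat\Phi\circ\Phi^{-1}$ is the identity on $\{\rho\ge0\}$. We replace $\hat g$ by $\psi^*\hat g$, which preserves the hypotheses, and use $z=(y,x)$ as coordinates. Both metrics now have the form $dx^2+h(x,y,dy)$, and
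\begin{equation}\label{support}
\{\rho\le0\}\cap\{x\ge0\}\cap\overline Q=\{0\}.
\end{equation}
We must show that $g=\hat g$ near $0$.

Choose an orthonormal frame along $H$ whose last vector is $\pa_x$ and which is the coordinate frame at $0$. Extend it by parallel transport along the $x$-lines, once for each metric. This gives frames $e_i$ and $\hat e_i$, with $e_n=\hat e_n=\pa_x$. Let $E$ be the matrix with columns $e_i$, and put
\[
\Gamma_{ijk}=g(\nabla_{e_i}e_j,e_k),\qquad R_{ijkl}=g(R(e_i,e_j)e_k,e_l),
\]
where $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. Define $\hat E,\hat\Gamma,\hat R$ in the same way from $\hat g$ and $\hat e_i$. Our unknowns are the differences of these arrays,
\[
q=(\hat E-E,\ \hat\Gamma-\Gamma),\qquad r=\hat R-R .
\]
Both vanish on $\{\rho\ge0\}$, and $r$ takes values in $\cR$.

\begin{lemma}\label{lem:ode}
For small $\ep$, we have $\|e^{x/\ep^2}q\|\le C\ep^2\|e^{x/\ep^2}r\|$.
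\end{lemma}

\begin{proof}
Since $\nabla_{e_n}e_i=0$, we have $[\pa_x,e_i]=-\nabla_{e_i}e_n$. Together with the definition of $R(e_n,e_i)e_j$, this gives
\[
\pa_xe_i=-\sum_k\Gamma_{ink}e_k,\qquad\pa_x\Gamma_{ijk}=R_{nijk}-\sum_l\Gamma_{inl}\Gamma_{ljk}.
\]
The same equations hold with hats, so $|\pa_xq|\le C(|q|+|r|)$. Now integrate $\pa_x(e^{2x/\ep^2}|q|^2)$ over $Q$. Since $q$ vanishes on the top face, the integral is nonpositive. Hence
\[
\ep^{-2}\|e^{x/\ep^2}q\|\le\|e^{x/\ep^2}\pa_xq\|\le C\|e^{x/\ep^2}q\|+C\|e^{x/\ep^2}r\| .
\]
For small $\ep$ the first term on the right is absorbed.
\end{proof}

\subsection{Pseudolinearization of the Jacobi equation}

\begin{lemma}\label{lem:identity}
For small $T$ there are $\cV,\sJ,\hat\sJ,\mathsf D$ as in Proposition~\ref{prop:est} for which \eqref{identity} holds.
\end{lemma}

\begin{proof}
Let $\Omega(z,v)$ be the antisymmetric matrix with entries $\Omega_{kj}=\sum_iv_i\Gamma_{ijk}(z)$. In frame components, the geodesic and Jacobi equations are
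\begin{equation}\label{odes}
\dot z=Ev,\qquad\dot v=-\Omega v,\qquad\dot J=-\Omega J+J',\qquad\dot J'=-\Omega J'-R(J,v)v ,
\end{equation}
where $J'$ is the covariant derivative of $J$. The same equations with hats describe $\hat g$ in its own frame.

Choose $\cV$ so small that \eqref{H} holds on it and $\rho(\gamma_{z,v}(t))>0$ for $T/2\le|t|\le T$. Let $Z(t)=(\gamma_{z,v}(t),v(t))$ be the $g$-orbit of $(z,v)\in\cV$. Let $\hat Z(t)$ be the $\hat g$-orbit with $\hat Z(-T)=Z(-T)$, and denote its velocity by $\hat v(t)$. For small $T$ both orbits stay over $Q$. By \eqref{H}, the difference $\Delta=\hat Z-Z$ vanishes at $t=\pm T$.

For smooth functions $f,\hat f$ on $Q\times\R^n$,
\begin{equation}\label{mvt}
\hat f(\hat Z)-f(Z)=(\hat f-f)(Z)+\Big(\int_0^1d\hat f(Z+\tau\Delta)\,d\tau\Big)\Delta .
\end{equation}
Applied to the first two equations in \eqref{odes}, this gives
\begin{equation}\label{Delta}
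\dot\Delta=\mathsf B\Delta+\mathsf Cq .
\end{equation}
Here and below, $q$ and $r$ are evaluated at $\gamma_{z,v}(t)$, and sans-serif coefficients are smooth in $(z,v,t)$.

Let $J=\sJ a$ be the $g$-Jacobi field along $Z$ with $J(0)=a$ and $J'(0)=0$. Let $\hat J=\hat\sJ b$ be the $\hat g$-Jacobi field along $\hat Z$ with $\hat J(0)=b$ and $\hat J'(0)=0$. The velocity is itself such a Jacobi field, so $v(t)=\sJ v$. Using the Euclidean product of components, form
\[
W=J'\cdot\hat J-J\cdot\hat J' .
\]
We claim that $W(T)=W(-T)$. Differentiating \eqref{H} shows that the $\hat g$-Jacobi field with the same Cauchy data as $J$ at $-T$ also has the same Cauchy data as $J$ at $T$. Its Wronskian with $\hat J$ is constant. The metrics and frames agree near both ends, so this constant equals $W(\pm T)$.

By \eqref{odes} and the symmetries of $\Omega$, $\hat\Omega$ and $\hat R$,
\[
\dot W=\hat R(J,\hat v,\hat v,\hat J)-R(J,v,v,\hat J)+(\hat\Omega-\Omega)J'\cdot\hat J-(\hat\Omega-\Omega)J\cdot\hat J' .
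\]
In this formula $\hat R,\hat\Omega,\hat v$ are evaluated at $\hat Z(t)$, and $R,\Omega,v$ at $Z(t)$. Apply \eqref{mvt} to the differences. Since $J'$ and $\hat J'$ vanish at $t=0$, we obtain
\[
\dot W=r(\sJ a,\sJ v,\sJ v,\hat\sJ b)+t\,\mathsf C_1q+\mathsf B_1\Delta ,
\]
with row vectors $\mathsf B_1,\mathsf C_1$ bilinear in $(a,b)$.

To remove $\Delta$, let the row vector $\mathsf L$ solve $\dot{\mathsf L}+\mathsf L\mathsf B=\mathsf B_1$ with $\mathsf L=0$ at $t=0$. Then \eqref{Delta} gives
\[
\frac d{dt}(W-\mathsf L\Delta)=r(\sJ a,\sJ v,\sJ v,\hat\sJ b)+t\,\big(\mathsf C_1-t^{-1}\mathsf L\mathsf C\big)q ,
\]
and $t^{-1}\mathsf L$ is smooth. The integral of the left side over $[-T,T]$ is zero. The right side vanishes for $|t|\ge T/2$, so we may insert $\kappa$. This is \eqref{identity}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
By \eqref{support} and Lemma~\ref{lem:identity}, Proposition~\ref{prop:est} applies. Combined with Lemma~\ref{lem:ode}, it gives
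\[
\|e^{x/\ep^2}q\|\le C\ep\|e^{x/\ep^2}q\|+Ce^{-c/\ep^2}.
\]
For small $\ep$, therefore, $\|e^{(x+c)/\ep^2}q\|\le2C$. Letting $\ep\to0$ shows that $q=0$ on $\{x>-c\}$. There the two metrics have a common orthonormal frame, so they are equal.\qed

\section{Boundary rigidity}\label{sec:rigidity}

\subsection{Preliminaries}
We need two known facts about the boundary, and include their short proofs. The first is due to Michel \cite{Michel}. For the second, see \cite{LSU,SU-lens}.

Let $Y\subset\bo$ be a compact set along which $\bo$ is strictly convex for $g$. Extend $g$ across $\bo$. Near $Y$ the boundary has a defining function that is negative on $M^\circ$ and has positive Hessian. So the minimizing geodesic between two nearby boundary points near $Y$ is a chord. Conversely, every short chord near $Y$ is such a minimizer.

\begin{lemma}\label{lem:dist}
Let $\bo$ be strictly convex for both metrics along the compact set $Y$. There is $\ell_0>0$ with the following property. If $U\subset\bo$ is open and $d_g=d_{\hat g}$ on $U\times U$, then the lens data agree near every $\beta$ over $Y$ whose $g$-chord has length less than $\ell_0$ and both ends in $U$.
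\end{lemma}

\begin{proof}
The behavior of $d_g$ at the diagonal determines the metric induced on $U$. Near the diagonal and off it, $d_g$ is smooth and equals the length of the short chord $\gamma$. By the first variation formula, its tangential gradients at the two ends are the tangential parts of $-\dot\gamma(0)$ and $\dot\gamma(\ell)$. The same is true for $\hat g$.
\end{proof}

\begin{lemma}\label{lem:jets}
Let $\bo$ be strictly convex at $p$ for both metrics, and let the lens data agree near a unit vector $v_0\in T_p\bo$. Then $g$ and $\hat g$, each written in its own boundary normal coordinates, have the same Taylor series at all boundary points near $p$.
\end{lemma}

\begin{proof}
Identify the two coordinate systems, and let $d$ be the distance to $\bo$. Then $f=\hat g-g$ has only tangential components and vanishes on $\bo$. Let $V$ be a small open neighborhood of $v_0$ in the unit sphere bundle of $\bo$. Suppose that over its projection $f=d^kf_k+O(d^{k+1})$, with $k\ge1$ and $f_k\not\equiv0$.

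A nonzero quadratic form cannot vanish on an open set of directions, so $f_k(v,v)\ne0$ for some $v\in V$. Exchanging the metrics if necessary, assume $f_k(v,v)<0$. For $\beta$ close to $v$ with $|\beta|<1$, we then have $f(\dot\gamma,\dot\gamma)<0$ in the interior of the $g$-chord $\gamma$ of $\beta$. So the $\hat g$-length of $\gamma$ is less than $\ell(\beta)=\hat\ell(\beta)$. But the $\hat g$-chord of $\beta$ has the same ends and is minimizing, a contradiction.
\end{proof}

\subsection{Semiglobal and global lens rigidity. Proof of Theorems~\ref{thm:semi} and~\ref{thm:global}}
As in \cite{SUV}, we move down through the level sets. We continue only a \emph{local} isometry and prove injectivity at the end. This removes the need for a uniform step size.

Assume the hypotheses of Theorem~\ref{thm:semi}. Since $n\ge3$, at each $p\in M_0\cap\bo$ there is a unit vector tangent to both $\bo$ and the level set. So Lemma~\ref{lem:jets} applies at $p$. After deleting a closed subset of $\bo$ disjoint from $M_0$, we may assume that strict convexity and the conclusion of that lemma hold on all of $\bo$.

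Attach an exterior collar to $M$ using the boundary normal coordinates of $g$, and extend $g$ and $\fol$ smoothly. This gives a manifold without boundary $\tilde M=M\cup M_e$, where $M_e$ is the open exterior. Attach the same collar, with the same metric, using the boundary normal coordinates of $\hat g$. By Lemma~\ref{lem:jets}, this gives a smooth Riemannian manifold $(\hat M,\hat g)$, again with $\hat M=M\cup M_e$. A geodesic entering $M$ from $M_e$ with data in $D$ returns to $M_e$ at the same time, and with the same velocity, in both manifolds.

Replacing $\fol$ by $e^{A\fol}$ with $A$ large, we may assume $\Hess_g\fol>0$ on $M_0$. Call a geodesic starting in $M_0$ \emph{ascending} if initially $d\fol(\dot\gamma)\ge0$. Along it, $\fol$ is strictly increasing and uniformly convex as long as it stays in $M$. So it remains in $M_0$ until, after a finite time, it enters $M_e$.

Put $\cU_\lev=M_e\cup\{\fol>\lev\}\subset\tilde M$. A local isometry from an open set containing $M_e$ into $\hat M$ is \emph{admissible} if it is the identity on $M_e$ and sends points of $M^\circ$ to $M^\circ$. By continuity, it fixes the points of $\bo$ in its domain. Recall that two local isometries of a connected manifold coincide if they have the same $1$-jet at one point. For $\lev\ge\lev_0$, ascending geodesics join every point of $\cU_\lev$ to $M_e$ within $\cU_\lev$. So there is at most one admissible map on $\cU_\lev$.

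\begin{lemma}\label{lem:step}
If $\lev\ge\lev_0$, an admissible map $\psi$ on $\cU_\lev$ has an admissible extension whose domain contains $M\cap\{\fol=\lev\}$.
\end{lemma}

\begin{proof}
Fix $p\in M$ with $\fol(p)=\lev$, and a unit vector $v_0\in\ker d\fol(p)$. Write $\gamma_v$ for the geodesic of $\tilde M$ with initial velocity $v$. Both halves of $\gamma_{v_0}$ are ascending. So there are $s_-<0<s_+$ such that $\gamma_{v_0}(s_\pm)\in M_e$, the segment between these times meets $M$ in a single chord, and $\gamma_{v_0}(s)\in\cU_\lev$ on it for $s\ne0$.

For $v$ near $v_0$, the corresponding segment of $\gamma_v$ meets $M$ in at most one chord, whose data lie in $D$. This follows from transversality if the chord of $v_0$ is nondegenerate, and from the strict convexity of $\bo$ otherwise. Hence the geodesic $\hat\gamma_v$ of $\hat M$ that agrees with $\gamma_v$ near $s_-$ also agrees with it near $s_+$. A local isometry maps geodesics to geodesics. So, for each small $T>0$ and all $v$ close enough to $v_0$,
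\begin{equation}\label{ends}
\psi\circ\gamma_v=\hat\gamma_v\quad\text{on }[s_-,-T]\cup[T,s_+].
\end{equation}

Let $\hat p=\hat\gamma_{v_0}(0)$. If $p\in M^\circ$, then $\hat p$ is an interior point of a $\hat g$-chord, so $\hat p\in M^\circ$. By \eqref{ends}, $\psi(\gamma_{v_0}(s))\to\hat p$ as $s\to0$. Now $\psi$ preserves lengths, and $\{\fol>\lev\}$ is locally a half-space. Therefore $\psi(z)\to\hat p$ whenever $z\to p$ with $\fol(z)>\lev$.

Take $z_0=\exp_p(\tau\nabla\fol)$, with $\tau>0$ small. Then
\[
\Psi=\exp_{\psi(z_0)}\circ\,d\psi_{z_0}\circ\exp_{z_0}^{-1}
\]
is a diffeomorphism from a ball about $z_0$ containing $p$ onto an open subset of $\hat M$. For $z$ near $p$, the function $\fol$ is monotone on the short geodesic from $z_0$ to $z$. If $\fol(z)>\lev$, this geodesic lies in $\cU_\lev$, and so $\Psi(z)=\psi(z)$.

Thus $g=\Psi^*\hat g$ on $\{\fol\ge\lev\}$ near $p$. Moreover, \eqref{ends}, which holds for every choice of $v_0$, is condition \eqref{H} for these two metrics. Apply Proposition~\ref{prop:local} with $\rho=\fol-\lev$, and compose the result with $\Psi$. We obtain an isometry $\psi_p$ from a neighborhood $O_p$ of $p$ onto a neighborhood of $\hat p$, equal to $\psi$ where $\fol>\lev$.

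If $p\in M^\circ$, shrink $O_p$ so that it and its image lie in $M^\circ$. If $p\in\bo$, shrink it so that $O_p\cap M_e$ is connected. This set contains points of $\gamma_{v_0}$ with $\fol>\lev$, and near them $\psi_p$ is the identity. So $\psi_p$ is the identity on $O_p\cap M_e$. Being a diffeomorphism, it then preserves the interior side of $\bo$ near $p$. In both cases we may assume that $\psi_p=\psi$ on $O_p\cap\cU_\lev$ and $\psi_p(O_p\cap M^\circ)\subset M^\circ$.

Finally, choose metric balls $B(p,3\delta_p)\subset O_p$. Suppose that $B(p,\delta_p)$ meets $B(p',\delta_{p'})$, with $\delta_{p'}\le\delta_p$. The latter ball is connected, lies in $O_p\cap O_{p'}$, and meets $\cU_\lev$. So $\psi_p=\psi_{p'}$ on it. Thus $\psi$ and the maps $\psi_p|_{B(p,\delta_p)}$ fit together.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semi}]
For large $\lev$ we have $\cU_\lev=M_e$, and the identity is admissible. Let $\lev$ be the infimum of the levels $\ge\lev_0$ at which an admissible map exists. By uniqueness, the infimum is attained. Lemma~\ref{lem:step} and the compactness of $M_0$ rule out $\lev>\lev_0$. Applying the lemma once more, we get an admissible $\psi$ whose domain contains $M_0$.

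Suppose that $\psi(z_1)=\psi(z_2)$ with $z_1,z_2\in M_0$. Take a unit vector $v_1\in\ker d\fol(z_1)$, and let $v_2$ be the vector at $z_2$ with $d\psi(v_2)=d\psi(v_1)$. Changing both signs if necessary, we may assume that $\gamma_{v_1}$ and $\gamma_{v_2}$ are both ascending. They have the same image under $\psi$. Since $\psi^{-1}(M_e)=M_e$, they enter $M_e$ at the same time. There $\psi$ is the identity, so the two geodesics coincide, and $z_1=z_2$.

Thus the local diffeomorphism $\psi$ is injective on the compact set $M_0$, and hence on a neighborhood of it. Its restriction to $M$ is the required embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Apply Theorem~\ref{thm:semi} with $M_0=M$. The image $\psi(M)$ is open and closed in $M$, and it contains $\bo$. Every component of $M$ meets $\bo$, since $\fol$ has no critical points. So $\psi$ is onto.
\end{proof}

\subsection{Local boundary rigidity. Proof of Theorems~\ref{thm:precise} and~\ref{thm:local}}

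\begin{proof}[Proof of Theorem~\ref{thm:precise}]
For small $c_1>0$, the convexity assumptions hold on the compact set $\{\fol\ge-c_1\}$. Let $Y$ be its intersection with $\bo$, and let $\ell_0$ be given by Lemma~\ref{lem:dist}. For large $A$, the Hessian of $e^{A\fol}$ has a positive lower bound on $\{\fol\ge-c_1\}$. So, for $c_0\le c_1$, a chord tangent to a level set in $\{\fol\ge-c_0\}$ has length $O(\sqrt{c_0})$. Choose $c_0$ so that this length is less than $\ell_0$.

Let $0<c'<c<c_0$. Chords tangent to a level set in $M_0=\{\fol\ge-c'\}$ have their ends in $O_c\cap\bo$. By Lemma~\ref{lem:dist}, Theorem~\ref{thm:semi} applies and gives an isometric embedding of $O_{c'}$ fixing the boundary. This embedding is unique: its $1$-jet on $\bo$ is determined, and ascending geodesics join every point of $O_{c'}$ to $\bo$. Letting $c'\to c$ gives the embedding of $O_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
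For (i), let $\rho\le0$ be a boundary defining function, and let $z$ be coordinates centered at $p$. For small $\nu>0$, the function $\fol=\rho-\nu|z|^2$ satisfies \eqref{F} at $p$, and it is negative elsewhere. Extend it to $M$ so that it remains negative off $p$ and is constant outside a compact neighborhood of $p$. For small $c$ we have $O_c\cap\bo\subset U$, and Theorem~\ref{thm:precise} applies.

For (ii), note that an isometry fixing the boundary maps normal geodesics to normal geodesics. So each map from (i) agrees, near its base point, with the map that identifies the boundary normal coordinates of $g$ with those of $\hat g$. That map is a diffeomorphism between neighborhoods of $\bo$, and it is therefore an isometry near $\bo$.
\end{proof}

\end{document}
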